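\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\V{\mathcal V}
\def\B{\mathcal B}
\def\NN{\mathcal N}
\def\e{\epsilon}
\def\Id{\mathrm{Id}}
\def\dist{\mathrm{dist}}
\def\CH{C^{1+\text{H\"older}}}

\begin{document}

\title[Classification of rigid Anosov automorphisms]
{Classification of rigid Anosov automorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all Anosov automorphisms $L$ of $\T^d$ for which conjugacy of
periodic data implies smooth conjugacy. This holds, locally or globally, if and
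only if some power of $L$ has irreducible minimal polynomial. We also prove that
the Lyapunov exponents of periodic orbits alone suffice if and only if $L$ is
irreducible. For perturbations of any irreducible $L$ it is enough to know the
exponents of an invariant volume. An example on $\T^3$ shows that this last
result does not hold globally.
\end{abstract}

\maketitle

\section{Introduction}

A matrix $L\in GL(d,\Z)$ with no eigenvalues on the unit circle defines an
{\em Anosov automorphism} of $\T^d=\R^d/\Z^d$. These maps are the topological
models for all Anosov diffeomorphisms of the torus. By the theorem of Franks and
Manning \cite{F,M}, if $f$ is an Anosov diffeomorphism homotopic to $L$, for
instance a $C^1$-small perturbation of $L$, then there is a bi-H\"older
homeomorphism $h$ homotopic to the identity such that
$$
h\circ L=f\circ h .
$$
Any two conjugacies differ by an affine map \cite{Wal}, so all of them have the
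same regularity.

If $h$ is a $C^1$ diffeomorphism, then $D_pf^n$ is conjugate to $L^n$ whenever
$f^np=p$. When this condition holds we say that $f$ and $L$ have the {\em same
periodic data}. A weaker condition is that they have the {\em same periodic
exponents}: the eigenvalues of $D_pf^n$ and of $L^n$ have the same moduli,
counted with multiplicity. The rigidity problem asks for which $L$ such
conditions force $h$ to be smooth. It is called local when $f$ is assumed to be
close to $L$, and global otherwise.

On $\T^2$ periodic data always suffice \cite{LM,L1}, while on $\T^4$ de la Llave
found counterexamples \cite{L1,L2}, see also \cite{G,D}. Most later work concerns
{\em irreducible} automorphisms, those whose characteristic polynomial is
irreducible over $\Q$. For these, local rigidity was proved by Gogolev \cite{G}
when the eigenvalues have distinct moduli, and by Gogolev, Kalinin and Sadovskaya
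\cite{GKS1} when no three eigenvalues share a modulus. DeWitt and Gogolev
\cite{DG} made the latter result global. Recently Wang \cite{W} proved that, for
any irreducible $L$, a $C^2$ Anosov diffeomorphism homotopic to $L$ with the same
periodic data is $\CH$ conjugate to $L$.

Some reducible automorphisms are rigid too. Kalinin and Sadovskaya \cite{KS2}
considered {\em weakly irreducible} $L$, for which all irreducible factors of the
characteristic polynomial have the same set of moduli of roots. They proved global
rigidity when $L$ is also diagonalizable and no three eigenvalues share a modulus.
For other weakly irreducible $L$ their results require boundedness or H\"older
continuity of the matrices that conjugate $D_pf^n$ to $L^n$.

Our first theorem settles the problem for every Anosov automorphism of a torus.

\begin{theorem}\label{main}
For an Anosov automorphism $L$ of $\T^d$ the following are equivalent.
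\begin{itemize}
\item[(a)] For some $N\ge1$ the minimal polynomial of $L^N$ is irreducible over $\Q$.
\item[(b)] Every $\CH$ Anosov diffeomorphism which is homotopic to $L$ and has the
same periodic data is $\CH$ conjugate to $L$.
\item[(c)] Every analytic volume preserving diffeomorphism which is sufficiently
$C^\infty$ close to $L$ and has the same periodic data is $C^1$ conjugate to $L$.
\end{itemize}
\end{theorem}

For example, $L_0\times\dots\times L_0$ is globally rigid for every irreducible
Anosov $L_0$. Already the case of $L_0\times L_0$, where $L_0\in SL(3,\Z)$ has a
pair of complex eigenvalues, is not covered by the results above.

In another direction, one can ask whether Lyapunov exponents alone determine the
smooth conjugacy class of $L$. Saghin and Yang \cite{SY} showed that a volume
preserving perturbation with the same volume exponents is $\CH$ conjugate to $L$,
provided that $L$ is irreducible and its eigenvalues have distinct moduli. This was
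extended in \cite{GKS2} to the case when $L^4$ is irreducible and no three
eigenvalues share a modulus. Our second theorem gives the exact condition.

\begin{theorem}\label{lyap}
For an Anosov automorphism $L$ of $\T^d$ the following are equivalent.
\begin{itemize}
\item[(a)] $L$ is irreducible.
\item[(b)] Every $\CH$ Anosov diffeomorphism which is homotopic to $L$ and has the
same periodic exponents is $\CH$ conjugate to $L$.
\item[(c)] For each $\alpha\in(0,1)$ there is a $C^1$ neighborhood of $L$ in which
every $C^{1+\alpha}$ diffeomorphism whose measure of maximal entropy has the
Lyapunov exponents of $L$ is $\CH$ conjugate to $L$.
\item[(d)] Statement {\rm(c)} holds for volume preserving diffeomorphisms, with the
volume in place of the measure of maximal entropy.
\end{itemize}
\end{theorem}

Part (b) strengthens the theorem of \cite{W}. Nothing is assumed about the
arguments of the eigenvalues of $D_pf^n$ or about its Jordan form, and $f$ need
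not be $C^2$. We note that (c) implies (d), since by the Pesin formula an invariant
volume with the exponents of $L$ has maximal entropy. The automorphisms in part (a)
of both theorems are weakly irreducible. Hence, by \cite{KSW}, the conjugacy is
$C^\infty$ whenever $f$ is.

We keep the induction over Lyapunov subspaces from \cite{G,GKS1}. As in \cite{W},
we use the dominated splitting from \cite{DG} and the invariant flags from
\cite{KS1}, and we pass from regularity along a conformal sub-bundle to regularity
along a whole Lyapunov bundle. Density of a linear subfoliation was also used to
propagate regularity in \cite{GKS3}. Our way of making this passage is different.
We write $h$ in linearizing coordinates and prove that it becomes linear, by showing
that its second differences do not depend on the base point. This needs neither
small divisor estimates nor integrability of the intermediate bundles.

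We prove the rigidity statements in Section 2, except for one step which concerns
the exponents of a single measure and is carried out in Section 3. The Appendix
contains the examples that prove necessity of (a) in both theorems. There we also
show that closeness to $L$ cannot be dropped from Theorem \ref{lyap}(c) and (d),
even on $\T^3$.

\section{Proof of Theorems \ref{main} and \ref{lyap}}

\subsection{Notation and outline of the proof}
In view of Examples \ref{ex1} and \ref{ex2}, we only need to deduce rigidity from
(a). In Theorem \ref{main} we replace $L$ and $f$ by their $N$th powers, keeping the
same $h$. Thus we assume that the minimal polynomial of $L$ is irreducible, that $f$
is a $C^{1+\alpha}$ Anosov diffeomorphism homotopic to $L$, and that one of the
following holds.
\begin{itemize}
\item[(A)] $L$ is irreducible, and $f$ has the same periodic exponents.
\item[(B)] $f$ and $L$ have the same periodic data.
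\item[(C)] $L$ is irreducible, $f$ is sufficiently $C^1$ close to $L$, and the
measure of maximal entropy $h_*(\mathrm{Leb})$ has the exponents of $L$.
\end{itemize}
We will show that $h$ is a $\CH$ diffeomorphism.

The matrix $L$ is diagonalizable over $\C$. We index its distinct Lyapunov exponents
$\chi_i$ in increasing order so that the positive ones are $\chi_1<\dots<\chi_l$.
Let $\R^d=\bigoplus E_i$ be the corresponding splitting, let $E^s$ and $E^u$ be the
stable and unstable subspaces, and let $E_{\ge k}=E_k\oplus\dots\oplus E_l$. We use
an inner product for which the $E_i$ are orthogonal and $e^{-\chi_i}L|_{E_i}$ are
isometries. The dot denotes the standard bilinear pairing on $\C^d$.

\begin{lemma}\label{dense}
Let $\sigma$ be an eigenvalue of $L$. For each nonzero $m\in\Z^d$ there is
$v\in\C^d$ with $Lv=\sigma v$ and $m\cdot v\ne0$. In particular, each $E_i$ has
dense image in $\T^d$.
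\end{lemma}

\begin{proof}
The vectors $m\in\Q^d$ that annihilate $\ker(L-\sigma)$ form a subspace invariant
under the transpose $L^T$. If it is nonzero, the restriction of $L^T$ to it has the
same minimal polynomial as $L$. Its complexification then contains a
$\sigma$-eigenvector of $L^T$. This vector annihilates every eigenspace of $L$, which
is impossible.
\end{proof}

We use the same letters for $f$, $h$ and their lifts to $\R^d$. For $x\in\T^d$ and
$t\in\R^d$ we set
$$
\Delta_x(t)=h(x+t)-h(x)\in\R^d,\qquad A^n_x=D_{h(x)}f^n,\qquad A_x=A^1_x .
$$
Then $A$ is a H\"older cocycle over $L$. We have
$\Delta_x(t+s)=\Delta_x(t)+\Delta_{x+t}(s)$, and there are $C,c>0$ such that
\begin{equation}\label{bounded}
|\Delta_x(t)-t|\le C\ \text{ for all }t,\qquad |\Delta_x(t)|\ge c\ \text{ for }|t|\ge1,
\end{equation}
\begin{equation}\label{taylor}
|\Delta_{Lx}(Lt)-A_x\Delta_x(t)|\le C|\Delta_x(t)|^{1+\alpha}.
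\end{equation}
The last inequality is Taylor's formula for $f$. We will use two known results.

\vskip.2cm
\noindent\cite[Theorems 1.3 and 3.10]{DG}
{\it If a H\"older linear cocycle over $L$ has the same Lyapunov exponents
$\lambda_1\ge\dots\ge\lambda_d$ at all periodic orbits, and
$\lambda_j>\lambda_{j+1}$, then it has a dominated splitting of index $j$.}

\vskip.2cm
\noindent\cite[Theorems 3.9 and 3.10]{KS1}
{\it Let $F$ be a $\beta$-H\"older linear cocycle over $L$ on a $\beta$-H\"older
bundle $\E$, with all exponents at all periodic orbits equal to zero. Then
$\sup_x\|F^n_x\|$ grows at most polynomially in $|n|$. Moreover, there is a flag of
$\beta$-H\"older invariant sub-bundles
\begin{equation}\label{flag}
0=\V^0\subset\V^1\subset\dots\subset\V^q=\E
\end{equation}
such that $F$ is isometric on each $\V^j/\V^{j-1}$ for some H\"older Riemannian
metric.}
\vskip.2cm

\noindent
(In \cite{KS1} the cocycle is isometric after multiplication by a positive H\"older
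function. Here this function is a coboundary by the Liv\v{s}ic Theorem
\cite[Theorem 19.2.1]{KH}, and we absorb it into the metrics.)

In all three cases there is an $A$-invariant splitting $\R^d=\bigoplus\E^i_x$ with
$\dim\E^i_x=\dim E_i$ and
\begin{equation}\label{rates}
\|A^n_x|_{\E^i_x}\|\le Ce^{n\chi_i+|n|\e}\quad\text{for all }x\in\T^d,\ n\in\Z .
\end{equation}
Dominated splittings of H\"older cocycles are H\"older continuous, and we fix
$\beta>0$ such that $h$, $A$ and the bundles $\E^i$ are $\beta$-H\"older. In cases
(A) and (B) the splitting comes from the results just quoted, and \eqref{rates} holds
for every $\e>0$. In case (C) it is the continuation of the splitting for $L$, see
\cite{P}. Then $\beta$ depends only on $L$ and $\alpha$, and $\e\to0$ as $f\to L$ in
$C^1$. Thus we may assume that $\e$ is as small as we need relative to $\alpha$,
$\beta$ and the $\chi_i$. Constants $C$ and $c$ may depend on $f$ and $\e$. The
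exponents $\delta$ and $\delta'$ below do not depend on $\e$, and in case (C) they
depend only on $L$ and $\alpha$.

We now fix $k\in\{1,\dots,l\}$ and write
$$
E=E_k,\qquad \E=\E^k,\qquad \chi=\chi_k,\qquad \rho=e^{\chi}.
$$
By \eqref{rates} the cocycle $A|_\E$ is fiber bunched, so it has stable and unstable
holonomies \cite[Proposition 4.2]{KS1}. These are linear isomorphisms
$H_{x,y}:\E_x\to\E_y$, defined for $y=x+t$ with $t\in E^s$ or $t\in E^u$, and
continuous in $(x,t)$. They satisfy $H_{y,z}H_{x,y}=H_{x,z}$ along each leaf, and
$$
A_yH_{x,y}=H_{Lx,Ly}A_x,\qquad \|H_{x,x+t}-\Id\|\le C|t|^\beta\ \text{ for }|t|\le1 .
$$
They preserve every $\beta$-H\"older $A$-invariant sub-bundle $\V\subset\E$. Indeed,
let $t\in E^u$ and let $w\in\V_x$ be a unit vector. Then
$H_{x,y}w=A^n_{L^{-n}y}H_{L^{-n}x,L^{-n}y}A_x^{-n}w$ lies within
$Ce^{2n\e}|L^{-n}t|^\beta$ of $\V_y$, and this tends to zero. The stable case is
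symmetric.

We will prove by induction the following statement, which says that $h$ respects the
fast foliations:
\begin{equation}\tag{$S_k$}
|\Delta_{L^{-n}x}(L^{-n}t)|\le Ce^{-n(\chi_k-\e)}
\quad\text{for } x\in\T^d,\ n\ge0,\ t\in E_{\ge k},\ |t|\le1 .
\end{equation}
Statement $(S_1)$ holds because $h$ maps unstable leaves to unstable leaves. The
inductive step consists of four propositions, in each of which we assume $(S_k)$.

\begin{proposition}\label{chart}
There exist $\delta\in(0,\beta]$ and maps $\Phi_x:E_{\ge k}\to\E_x$, jointly
continuous in $x$ and the argument, with the following properties.
\begin{itemize}
\item[(i)] $\Phi_{Lx}(Lt)=A_x\Phi_x(t)$.
\item[(ii)] $\Phi_x(t+s)=\Phi_x(t)+H_{x+t,x}\Phi_{x+t}(s)$.
\item[(iii)] For $t\in E$ with $|t|\le1$,
$$|\Phi_x(t)-\Delta_x(t)|\le C|t|^{1+\delta}\quad\text{and}\quad
|\Phi_x(t)-\Phi_y(t)|\le C\,\dist(x,y)^\delta .$$
\item[(iv)] $\Phi_x(E)=\E_x$.
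\item[(v)] If $k<l$ and all $\Phi_x$ vanish on $E_{\ge k+1}$, then $(S_{k+1})$ holds.
\end{itemize}
\end{proposition}

\begin{proposition}\label{periodic}
At each periodic orbit all exponents of $A|_\E$ equal $\chi$.
\end{proposition}

In cases (A) and (B) this is immediate from the assumptions. Case (C) is treated in
Section 3. The next proposition is the main step.

\begin{proposition}\label{linear}
For each $x$ the map $\Phi_x|_E:E\to\E_x$ is a linear isomorphism.
\end{proposition}

\begin{proposition}\label{fast}
If $k<l$, then all $\Phi_x$ vanish on $E_{\ge k+1}$.
\end{proposition}

By induction these statements hold for all $k=1,\dots,l$. Proposition \ref{linear}
and (iii) show that $h$ is differentiable along $E_k$, and that its derivative
$\Phi_x|_{E_k}:E_k\to\E^k_x$ is invertible and H\"older in $x$. Applying this to
$f^{-1}$ we get the same for the stable spaces $E_i$. Thus all partial derivatives of
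$h$ are H\"older and $Dh$ is invertible, so $h$ is a $\CH$ diffeomorphism.

\subsection{Proof of Proposition \ref{chart}}
The map $\Phi_x$ is $h$ followed by a non-stationary linearization of the slowest
part of the fast leaf, compare with \cite{GK}. We construct it directly. Let $P_x$ be
the projection to $\E_x$ along the other bundles, and put $\chi_{l+1}=\infty$.

\begin{lemma}\label{sequence}
Let $x_n=L^{-n}x$ and $w_n=\Delta_{x_n}(L^{-n}t)$. Suppose that $|w_n|\le Me^{-an}$
for all $n\ge0$, where $a\ge\chi-\e$. Then the limit
\begin{equation}\label{Phi}
\Phi_x(t)=\lim_{n\to\infty}A^n_{x_n}P_{x_n}w_n
\end{equation}
exists. With $a'=\min\{a(1+\alpha/2),\,\chi_{k+1}-\e\}$ we have
\begin{equation}\label{est1}
|\Phi_x(t)-P_xw_0|\le CM^{1+\alpha},
\end{equation}
\begin{equation}\label{est2}
|w_n-A_x^{-n}\Phi_x(t)|\le C(M+M^{1+\alpha})e^{-a'n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r_j=w_j-A_{x_{j+1}}w_{j+1}$. By \eqref{taylor},
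$|r_j|\le CM^{1+\alpha}e^{-ja(1+\alpha)}$. For $N>n$,
$$
w_n=A^{N-n}_{x_N}w_N+\sum_{j=n}^{N-1}A^{j-n}_{x_j}r_j .
$$
We project this identity to $\E^i$ with $i\le k$ and let $N\to\infty$. Since
$a(1+\alpha)>\chi+\e$, the series converges, and its sum is at most
$CM^{1+\alpha}e^{-na(1+\alpha)}$. For $i<k$ the first term tends to zero, because
$\chi_i+\e<a$. For $i=k$ it follows that the limit \eqref{Phi} exists and that the
first term tends to $A^{-n}_x\Phi_x(t)$. This proves \eqref{est1}, and \eqref{est2}
for the components with $i\le k$. For $i>k$ we project the identity
$$
w_n=A^{-n}_xw_0-\sum_{j=0}^{n-1}A^{j-n}_{x_j}r_j
$$
and use $\|A^{j-n}|_{\E^i}\|\le Ce^{-(n-j)a'}$ together with $a'<a(1+\alpha)$.
\end{proof}

By $(S_k)$ the lemma applies to all $t\in E_{\ge k}$ with $a=\chi-\e$, and $M$ is
uniform for $t$ in a bounded set. So the convergence in \eqref{Phi} is locally uniform
and $\Phi$ is continuous. Property (i) is clear. To prove (ii), let $y=x+t$,
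$y_n=L^{-n}y$ and $w'_n=\Delta_{y_n}(L^{-n}s)$. Then
$$
\Phi_x(t+s)-\Phi_x(t)-H_{y,x}\Phi_y(s)
=\lim_{n\to\infty} A^n_{x_n}\big(P_{x_n}-H_{y_n,x_n}P_{y_n}\big)w_n' ,
$$
and the $n$th term is $O(e^{2n\e}|L^{-n}t|^\beta)$, which tends to zero.

For the first part of (iii) we write a nonzero vector in the unit ball of $E$ as
$L^{-n}t$ with $\rho^{-1}<|t|\le1$. We then use \eqref{est2} and (i), choosing
$\delta$ so that $a'\ge(1+\delta)\chi$. For the second part we note that the $n$th
term in \eqref{Phi} is within $Ce^{-n\alpha\chi/2}$ of the limit. Its $\beta$-H\"older
norm in $x$ is at most $CR^n$, where $R$ depends only on $L$ and on a bound for
$\|Df\|$. Hence
$$
|\Phi_x(t)-\Phi_y(t)|\le C\big(R^n\dist(x,y)^\beta+e^{-n\alpha\chi/2}\big)
\quad\text{for all }n\ge0,
$$
and it remains to optimize in $n$ and decrease $\delta$.

If $\Phi_x(t)=0$, then \eqref{est2} improves the decay rate of $w_n$ from $a$ to $a'$.
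After finitely many such steps the rate becomes $\chi_{k+1}-\e$. This proves (v).

Now we prove (iv). The points whose backward orbits approach that of $h(x)$ at the
rate $O(e^{-n(\chi-\e)})$ form a leaf of the fast unstable foliation of $f$. This leaf
is a $C^1$ manifold tangent to $\bigoplus_{i\ge k}\E^i$, see \cite{HPS}. By $(S_k)$
and invariance of domain, $h(x+E_{\ge k})$ is an open subset of the leaf. Given
$w\in\E_x$, we consider on this set the continuous tangent vector field whose value at
$h(x+t)$ is $H_{x,x+t}w$. By the Peano Theorem it has an integral curve
$$
\gamma(\tau)=h(x+t(\tau)),\qquad t(0)=0 .
$$
By \eqref{bounded} there is $c_0>0$, independent of $x$, such that for $|w|\le c_0$
the curve cannot reach $|t|=1$ in unit time. It is then defined for $0\le\tau\le1$.

Take $\tau,\tau'\in[0,1]$ and let $y=x+t(\tau)$ and $s=t(\tau')-t(\tau)$. Since
$\gamma$ is tangent to $\E$, estimating the length of $f^n\circ\gamma$ gives
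$$
|\Delta_{L^ny}(L^ns)|\le C|\tau'-\tau|\,e^{n\chi+|n|\e}\quad\text{for all }n\in\Z .
$$
Letting $n\to+\infty$ and using \eqref{bounded} we see that $s\in E$. In particular,
$t(1)\in E$. For $n\le0$ the inequality allows us to apply \eqref{est1} with
$M=C|\tau'-\tau|$, and so
$$
\Phi_y(s)=P_y(\gamma(\tau')-\gamma(\tau))+O(|\tau'-\tau|^{1+\alpha})
=(\tau'-\tau)H_{x,y}w+o(|\tau'-\tau|).
$$
By (ii) this means that $\frac{d}{d\tau}\Phi_x(t(\tau))=w$. Therefore
$\Phi_x(t(1))=w$, and $\Phi_x(E)$ contains the ball of radius $c_0$ for every $x$.
Since $A$ expands $\E$, (iv) follows from (i). \qed

\subsection{Proof of Proposition \ref{linear}}
In this subsection we restrict $\Phi_x$ to $E$. By (iv) and the equality of dimensions,
it suffices to prove that $\Phi_x$ is linear. By Proposition \ref{periodic} the cocycle
$\rho^{-1}A|_\E$ has a flag \eqref{flag}, and this flag is holonomy invariant. We show by
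descending induction on $j$ that $\Phi_x$ is linear modulo $\V^j_x$. For $j=q$ there is
nothing to prove. For the step from $j$ to $j-1$ we set
$$
\F=\E/\V^{j-1},\qquad \V=\V^j/\V^{j-1}\subset\F ,
$$
and keep the notation $A$, $H$, $\Phi$ for the induced objects on $\F$.

By the inductive assumption the map $R_x:E\to\F_x/\V_x$ induced by $\Phi_x$ is linear.
It is onto by (iv), so its kernel depends continuously on $x$. By (ii),
$R_x=H_{x+t,x}R_{x+t}$ for $t\in E$. Since $E$ is dense in $\T^d$, the kernel is a fixed
subspace $K\subset E$. It is $L$-invariant by (i), and $\Phi_x(K)=\V_x$ by (iv).

\begin{lemma}\label{layer}
The restriction $Q_x=\Phi_x|_K$ is linear, and $Q_x=H_{x+t,x}Q_{x+t}$ for all $t\in E$.
\end{lemma}

\begin{proof}
We use the metric on $\V$ for which $\rho^{-1}A$ is isometric. For $s\in K\setminus\{0\}$
the ratio $|\Phi_x(s)|/|s|$ is continuous and invariant under $(x,s)\mapsto(Lx,Ls)$, hence
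bounded. By (ii), each $\Phi_x|_K$ is then locally Lipschitz. Let $Q'_x$ be its derivative
at $0$, when it exists. By (ii) again, $\Phi_x|_K$ is differentiable at $s$ exactly when
$Q'_{x+s}$ exists, and the derivative is $H_{x+s,x}Q'_{x+s}$. The theorems of Rademacher
and Fubini now show that $Q'$ is a bounded measurable section defined almost everywhere on
$\T^d$. It satisfies $Q'_{Lx}L=A_xQ'_x$. Consequently the function
$$
I(t)=\int_{\T^d}\|H_{x+t,x}Q'_{x+t}-Q'_x\|\,dx,\qquad t\in E,
$$
satisfies $I(Lt)=I(t)$. Translations are continuous in $L^1$, so $I(t)\to0$ as $t\to0$.
Hence $I\equiv0$.

It follows that for almost every $x$ the derivative of $\Phi_x|_K$ equals $Q'_x$ almost
everywhere on $K$, and so $\Phi_x|_K=Q'_x$. Both claims extend to all $x$ by continuity
of $\Phi$.
\end{proof}

As before, the kernel of $Q_x$ is a fixed $L$-invariant subspace $K_0\subset K$. Let
$\ell:K\to\C$ be a nonzero $\R$-linear map which vanishes on $K_0$ and satisfies
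$\ell\circ L=\sigma\ell$ for some $\sigma\in\C$. Then $\sigma$ is an eigenvalue of $L|_K$
and $|\sigma|=\rho$. We define $\ell_x$ on $\V_x$ by $\ell_x\circ Q_x=\ell$, and extend it
to $\F_x$ using a H\"older projection $\F\to\V$. By (iii), $\ell_x$ is H\"older in $x$. Let
$$
u_x=\ell_x\circ\Phi_x:E\to\C .
$$
The vector $\Phi_x(t+s)-\Phi_x(t)-\Phi_x(s)$ lies in $\V_x$. Since $L$ is diagonalizable,
the functionals $\ell_x$ arising from all choices of $\ell$ separate the points of $\V_x$.
So it suffices to prove that $u_x$ is additive.

From (i) and (ii) we obtain, for $t,s\in E$,
\begin{align}
u_{Lx}(Lt)&=\sigma u_x(t)+b_x(t),\label{u1}\\
u_x(t+s)&=u_x(t)+u_{x+t}(s)+c_{x,t}(s),\label{u2}
\end{align}
where
$$
b_x=(\ell_{Lx}A_x-\sigma\ell_x)\circ\Phi_x,\qquad
c_{x,t}=(\ell_xH_{x+t,x}-\ell_{x+t})\circ\Phi_{x+t}.
$$
The functionals in parentheses vanish on $\V$, by (i) and Lemma \ref{layer}. Hence $b_x$
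and $c_{x,t}$ are linear and vanish on $K$. Also, $b_x$ is H\"older in $x$, $c_{x,t}$ is
continuous in $(x,t)$, and $c_{x,0}=0$.

We extend all real linear maps to the complexifications. For $v\in E\otimes\C$ we write
$\partial_v=\partial_{\operatorname{Re}v}+i\,\partial_{\operatorname{Im}v}$. Note that
$\ker(L-\sigma)\subset E\otimes\C$.

\begin{lemma}\label{coboundary}
If $Lv=\sigma v$, then $b_x(v)=\sigma\,(g(Lx)-g(x))$ for some continuous function
$g:\T^d\to\C$.
\end{lemma}

\begin{proof}
In cases (A) and (C) the eigenvalue $\sigma$ is simple. Hence $v\in K\otimes\C$ and
$b_x(v)=0$.

In case (B) let $L^np=p$. The vector $R_pv$ satisfies $A^n_pR_pv=\sigma^nR_pv$. Since
$A^n_p$ is diagonalizable, $R_pv$ has a lift $w\in\F_p\otimes\C$ with $A^n_pw=\sigma^nw$.
The vector $A^j_pw$ projects to $\sigma^jR_{L^jp}v$, and therefore
$$
\sigma^{-1}b_{L^jp}(v)=\sigma^{-j-1}\ell_{L^{j+1}p}(A^{j+1}_pw)-\sigma^{-j}\ell_{L^jp}(A^j_pw).
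$$
The sum over $0\le j<n$ telescopes to zero, and the Liv\v{s}ic Theorem applies.
\end{proof}

\begin{lemma}\label{constant}
If $Lv=\sigma v$, then for each $x$ the distribution $\partial_vu_x$ on $E$ is a constant.
\end{lemma}

\begin{proof}
Let $T_x=\partial_vu_x-g(x)$. Differentiating \eqref{u1} and using Lemma
\ref{coboundary} we get
$$
T_{Lx}\circ L=T_x .
$$
Differentiating \eqref{u2} in $s$ we see that $T_x(t+\cdot)-T_{x+t}$ is the constant
$$
\kappa(x,t)=c_{x,t}(v)+g(x+t)-g(x).
$$
The previous equation gives $\kappa(Lx,Lt)=\kappa(x,t)$. Since $\kappa$ is continuous and
$\kappa(x,0)=0$, iterating backward yields $\kappa\equiv0$.

We take $\theta\in C_c^\infty(E)$ with $\int\theta=1$ and set
$\theta_n=\rho^{n\dim E}\,\theta\circ L^n$. The function $F(x)=\langle T_x,\theta\rangle$
is continuous on $\T^d$, and
$$
\langle T_x(t+\cdot),\theta_n\rangle=\langle T_{x+t},\theta_n\rangle=F(L^n(x+t)).
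$$
As a distribution in $t\in E$, the left side converges to $T_x$. The right side converges
to the constant $\int F$. Indeed, by uniform approximation it is enough to check this for
$F(x)=e^{2\pi i\,m\cdot x}$ with $m\ne0$. By Lemma \ref{dense}, $m$ does not vanish on $E$.
So the right side is a plane wave on $E$ whose frequency grows as $\rho^n$, and it tends
weakly to zero.
\end{proof}

Now we consider the second difference
$$
D_x(t,s)=u_x(t+s)-u_x(t)-u_x(s).
$$
Since $c_{x,r}$ is linear, \eqref{u2} gives for $r\in E$
\begin{equation}\label{second}
\begin{aligned}
D_{x+r}(t,s)&=u_x(r+t+s)-u_x(r+t)-u_x(r+s)+u_x(r)\\
&=D_x(r+t,s)-D_x(r,s).
\end{aligned}
\end{equation}
We fix $t$ and $s$. By Lemma \ref{constant}, the function $r\mapsto D_{x+r}(t,s)$ is
annihilated by $\partial_v$ for each $v\in\ker(L-\sigma)$. Hence the Fourier coefficients
of the continuous function $x\mapsto D_x(t,s)$ satisfy $(m\cdot v)\widehat D(m)=0$ for all
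such $v$. By Lemma \ref{dense}, $\widehat D(m)=0$ for $m\ne0$. Thus $D_x=D$ does not depend
on $x$.

Now \eqref{second} says that $D$ is additive in the first variable. As it is symmetric and
continuous, it is bilinear. By \eqref{u1}, $D(Lt,Ls)=\sigma D(t,s)$. Taking norms we get
$\rho^2\|D\|=\rho\|D\|$, so $D=0$. Thus $u_x$ is additive, which completes the inductive
step. \qed

\subsection{Proof of Proposition \ref{fast}}
This step corresponds to \cite[Proposition 2.4]{GKS1}. Let $Q_x$ now denote the isomorphism
$\Phi_x|_E$, and for $t\in E_{\ge k}$ let
$$
G(x,t)=Q_x^{-1}H_{x+t,x}Q_{x+t},\qquad \pi_x(t)=Q_x^{-1}\Phi_x(t)\in E .
$$
We have $G(Lx,Lt)=L\,G(x,t)\,L^{-1}$, and $L$ is conformal on $E$. Hence
$$
\|G(x,t)-\Id\|=\|G(L^{-n}x,L^{-n}t)-\Id\|\to0,
$$
so $G=\Id$. Then (ii) becomes $\pi_x(t+s)=\pi_x(t)+\pi_{x+t}(s)$. For $s\in E$ we have
$\pi_x(s)=s$, and therefore
$$
\pi_x(t)+s=\pi_x(t+s)=s+\pi_{x+s}(t).
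$$
By density of $E$, the map $\pi_x=\pi$ does not depend on $x$. Thus $\pi:E_{\ge k}\to E$ is
additive and continuous, hence linear. It commutes with $L$ by (i), so it vanishes on
$E_{\ge k+1}$. \qed

\section{Exponents of a single measure}

In this section we prove Proposition \ref{periodic} in case (C). We keep the notation of
Section 2.1 and restrict $\Phi_x$ to $E$. The two lemmas below, like Proposition
\ref{chart}, hold for any $C^{1+\alpha}$ diffeomorphism that is sufficiently $C^1$ close to
$L$ and satisfies $(S_k)$. They need no assumption on the exponents.

\begin{lemma}\label{homeo}
Each $\Phi_x:E\to\E_x$ is a homeomorphism. If $y=x+s$ with $s\in E^s$, then
$$
|\Phi_y(t)-H_{x,y}\Phi_x(t)|=o(|\Phi_x(t)|)\quad\text{as }t\to0 .
$$
\end{lemma}

\begin{proof}
For small $t\ne0$ in $E$ we choose $n$ with $\rho^{-1}<|L^nt|\le1$. By (i) and (iii),
$$
\begin{aligned}
|\Phi_y(t)-H_{x,y}\Phi_x(t)|
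&=\big|(A^n_y)^{-1}\big(\Phi_{L^ny}(L^nt)-H_{L^nx,L^ny}\Phi_{L^nx}(L^nt)\big)\big|\\
&\le Ce^{-n(\chi-\e)}|L^ns|^\delta\le C(s)\,|t|^{1+\delta'}
\end{aligned}
$$
for some $\delta'\in(0,\delta]$ that depends only on $L$ and $\alpha$.

Next we bound $|\Phi_x(t)|$ from below. Let $\eta=\sup\|Df-L\|$ and
$z_j=\Delta_{L^jx}(L^jt)$, so that $|z_{j+1}-Lz_j|\le\eta|z_j|$. We write $z_j=z_j'+z_j''$
with $z_j'\in\bigoplus_{i\le k}E_i$ and $z_j''\in\bigoplus_{i>k}E_i$. Suppose that
$|z''_j|>|z'_j|$ for some $j$. For small $\eta$ this inequality persists for all larger $j$,
and $|z_j''|$ grows exponentially. This is impossible, since $z_j-L^jt$ is bounded. Hence
$|z_j''|\le|z_j'|$ for all $j$, which gives $|z'_{j+1}|\le(\rho+2\eta)|z_j'|$. By
\eqref{bounded},
$$
c\le|z_{n+1}|\le2(\rho+2\eta)^{n+1}|\Delta_x(t)| .
$$
For small $\eta$ we obtain $|\Delta_x(t)|\ge c|t|^{1+\delta'/2}$. By (iii) the same bound,
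with a smaller $c$, holds for $|\Phi_x(t)|$ when $t$ is small, uniformly in $x$. This proves
the second claim.

By (i) it also follows that $\Phi_x(t)\ne0$ for all $t\ne0$. So $\Phi_x$ is injective by
(ii). It is a homeomorphism by (iv) and invariance of domain.
\end{proof}

The next lemma takes the place of the entropy argument used in \cite{SY,GKS2}. It applies to
arbitrary invariant subquotients of $\E$.

\begin{lemma}\label{jacobian}
Let $\V'\subset\V$ be $\beta$-H\"older $A$-invariant sub-bundles of $\E$. Let $d'>0$ be the
rank of $\V/\V'$, and let $J_n(x)$ be the absolute value of the Jacobian of $A^n_x$ on
$\V/\V'$. Then
$$
\sup_{n\ge0}\int_{\T^d}\frac{\rho^{nd'}}{J_n(x)}\,dx<\infty .
$$
\end{lemma}

\begin{proof}
First we show that $K_x=\Phi_x^{-1}(\V_x)$ is a linear subspace independent of $x$. Let
$y\in x+E^s$, $w\in\V_x$, and $t(\tau)=\Phi_x^{-1}(\tau w)$. We write $t=t(\tau)$ and
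$r=t(\tau')-t(\tau)$. By (ii), $\Phi_{x+t}(r)=(\tau'-\tau)H_{x,x+t}w$. Using (ii) at $y$
and Lemma \ref{homeo} at $x+t$, we obtain
$$
\frac{d}{d\tau}\Phi_y(t(\tau))=H_{y+t,y}\,H_{x+t,y+t}\,H_{x,x+t}\,w .
$$
This vector lies in $\V_y$, since $\V$ is invariant under both holonomies. Hence
$\Phi_y(t(1))\in\V_y$, that is, $K_x\subset K_y$. Thus for each $t\in E$ the closed set
$\{x:\Phi_x(t)\in\V_x\}$ is a union of stable leaves. These leaves are dense, so $K_x=K$
does not depend on $x$. Now (ii) shows that $K$ is a subgroup of $E$. It is closed and
homeomorphic to $\V_x$, so it is a linear subspace of the same dimension. It is
$L$-invariant by (i).

Let $K'\subset K$ be the subspace corresponding to $\V'$. By (ii), $\Phi_x$ induces a
homeomorphism $K/K'\to\V_x/\V'_x$ fixing $0$. Let $\nu_x$ be the pullback of the volume under
this map. We identify $K/K'$ with the orthogonal complement of $K'$ in $K$, and denote its
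unit ball by $B$. By compactness, the image of $\partial B$ stays uniformly away from $0$ and
the image of $2B$ is uniformly bounded. Hence $\nu_x(B)\ge c$ and $\nu_x(2B)\le C$. By (i),
$$
\nu_x(\rho^{-n}B)=\nu_{L^nx}(B)/J_n(x)\ge c/J_n(x).
$$
By (ii), $\nu_{x+t}(\rho^{-n}B)\le C\nu_x(t+\rho^{-n}B)$ for $t\in B$. Therefore
$$
\int_B\frac{dt}{J_n(x+t)}\le C\int_B\nu_x(t+\rho^{-n}B)\,dt\le C\rho^{-nd'}\nu_x(2B).
$$
Integrating over $x\in\T^d$ completes the proof.
\end{proof}

In case (C) the exponents of $A|_\E$ with respect to the Lebesgue measure are exponents of
$L$. They lie within $\e$ of $\chi$, so all of them equal $\chi$. We apply the following
result.

\vskip.2cm
\noindent\cite[Theorem 3.4 and Corollary 3.8]{KS1}
{\it Let $F$ be a fiber bunched $\beta$-H\"older linear cocycle over $L$ with only one
Lyapunov exponent with respect to the Lebesgue measure. Then a power of a lift of $F$ to a
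finite cover of $\T^d$ preserves a flag of $\beta$-H\"older sub-bundles and continuous
conformal structures on its successive quotients.}
\vskip.2cm

We may take the cover to be connected, so that it is a torus $\R^d/\Gamma$. A further power
of the lifted base map fixes $0$, and so is induced by a power of $L$. The maps $\Phi$ and $H$
lift to the cover, and the proof of Lemma \ref{jacobian} applies there without change. Every
periodic point of $L$ lifts to a periodic point. Thus we may assume that $A|_\E$ itself
preserves the flag and the conformal structures.

Let $\V/\V'$ be one of the quotients and let $\varphi=d'\chi-\log J_1$. This is a H\"older
function with $\int\varphi=0$. By Lemma \ref{jacobian}, its Birkhoff sums $\varphi_n$ satisfy
$\int e^{\varphi_n}\le C$. If $\varphi$ were not a coboundary, then $\varphi_n/\sqrt n$ would
converge in law to a nondegenerate Gaussian \cite[Chapter 4]{PP}, and these integrals would be
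unbounded. Hence $\varphi$ is a coboundary, and $J_n(p)=\rho^{nd'}$ whenever $L^np=p$. Since
$A^n_p$ is conformal on $\V_p/\V'_p$, all its eigenvalues there have modulus $\rho^n$. This
holds for each quotient, and Proposition \ref{periodic} follows. \qed

\appendix
\section{Examples}

The first two examples complete the proofs of Theorems \ref{main} and \ref{lyap}. They are
skew products of the kind introduced by de la Llave in \cite{L1,L2} and used in \cite{G} and
in the appendix to \cite{GKS1}. What has to be checked is that they exist for every $L$
violating (a).

\begin{example}\label{ex1}
Let $L$ be a reducible Anosov automorphism. There is an analytic family $f_\e$ of analytic
volume preserving diffeomorphisms with $f_0=L$ such that for small $\e\ne0$:
\begin{itemize}
\item $D_xf_\e^n$ and $L^n$ have the same eigenvalues for all $x$ and $n$;
\item every ergodic measure of $f_\e$ has the Lyapunov exponents of $L$;
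\item $f_\e$ is not $C^1$ conjugate to $L$.
\end{itemize}
\end{example}

\begin{example}\label{ex2}
If no power of $L$ has irreducible minimal polynomial, then the family in Example \ref{ex1}
can be chosen so that $f_\e$ and $L$ have the same periodic data.
\end{example}

The third example shows that Theorem \ref{lyap}(c) and (d) are false globally. It also shows
that partial hyperbolicity cannot be omitted from the global theorem on $\T^3$ of Saghin and
Yang \cite[Theorem A]{SY}.

\begin{example}\label{ex3}
There exist an irreducible Anosov automorphism $L$ of $\T^3$ with real eigenvalues of distinct
moduli, and an analytic volume preserving Anosov diffeomorphism $f$ isotopic to $L$, such that:
\begin{itemize}
\item the volume is the measure of maximal entropy of $f$, and its Lyapunov exponents are those
of $L$;
\item $f$ is not $C^1$ conjugate to $L$.
\end{itemize}
\end{example}

\subsection{Construction of Example \ref{ex1}}
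For each irreducible factor of the characteristic polynomial of $L$ we consider the largest
modulus of its roots, and we let $r$ be the smallest of these numbers. Let $U\ne0$ be a proper
rational invariant subspace such that $L|_U$ is diagonalizable over $\C$ and has spectral
radius $r$. For instance, we can take a minimal rational invariant subspace corresponding to a
factor that realizes $r$. Since $\det L|_U=\pm1$, there is a nonzero $w\in U\cap E^u$. We choose
a nonzero $m\in\Z^d$ annihilating $U$ and set
\begin{equation}\label{skew}
f_\e(x)=Lx+\e\sin(2\pi\, m\cdot x)\,w .
\end{equation}
The derivative $Df_\e$ preserves $U$ and coincides with $L$ on $U$ and on $\R^d/U$. This gives
preservation of the volume and the first two properties.

Let $m_n=(L^T)^nm$ and
$$
\psi(x)=-\e\sum_{n\ge0}\sin(2\pi\, m_n\cdot x)\,L^{-n-1}w .
$$
The function $\psi$ takes values in $U$ and is constant along $U$. So $h=\Id+\psi$ is a
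homeomorphism, and a direct computation gives $h\circ L=f_\e\circ h$. The vectors $\pm m_n$ are
distinct, so the Fourier coefficient of $\psi$ at $m_n$ has norm $|\e|\,|L^{-n-1}w|/2$. This is
at least $c\,r^{-n}$.

On the other hand, the vectors $m_n$ span a rational $L^T$-invariant subspace, on which $L^T$
has spectral radius at least $r$. This subspace has a basis $m_0,\dots,m_j$, so the norm of
$(L^T)^n$ on it is at most $C|m_n|$. Hence $|m_n|\ge c\,r^n$. Thus $|m_n|\,|\widehat\psi(m_n)|$
does not tend to zero, and $h$ is not $C^1$. By \cite{Wal}, no other conjugacy is $C^1$ either.

\subsection{Construction of Example \ref{ex2}}
We fix $N$ such that any two eigenvalues of $L$ whose ratio is a root of unity have equal $N$th
powers.

Suppose first that the characteristic polynomial of $L^N$ has at least two distinct irreducible
factors. We take $U$ minimal as above. It lies in one primary component $X$ of $L^N$. Let
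$Y\ne0$ be the sum of the other primary components, and choose $m$ in \eqref{skew} annihilating
$X$. Then $D_pf^n_\e$ is block triangular with diagonal blocks $L^n|_X$ and $L^n|_Y$. By the
choice of $N$ these blocks have no common eigenvalues, so $D_pf^n_\e$ is conjugate to $L^n$.

Otherwise, the characteristic polynomial of $L^N$ is a power of an irreducible one. Then $r$ is
the spectral radius of $L$, and by the assumption $L$ is not diagonalizable. We write
$L=Se^{\NN}$, where $S$ and $\NN$ are commuting rational matrices, $S$ is diagonalizable over
$\C$, and $\NN\ne0$ is nilpotent. Let $j$ be the largest integer with $\NN^j\ne0$. We take
$U=\operatorname{im}\NN^j$ and choose $m$ annihilating $\ker\NN^j$, which contains $U$.

Let $\B$ be the space of matrices with image in $U$ that vanish on $\ker\NN^j$. It is invariant
under left and right multiplication by $S^{\pm1}$, and
$$
\B\B=\B\NN=\NN\B=0 .
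$$
The operator $\Theta(B)=S^{-1}BS$ on $\B$ is diagonalizable over $\C$. At the $i$th point of an
orbit we have $Df_\e=L+B_i$, with $B_i\in\B$ and $\|B_i\|\le C|\e|$. Hence
$$
D_pf^n_\e=S^n(e^{n\NN}+Z),\qquad Z=\sum_{i=0}^{n-1}\Theta^i(S^{-1}B_i).
$$
We decompose $Z=Z_0+(X-\Theta^nX)$ with $Z_0,X\in\B$ and $\Theta^nZ_0=Z_0$. Here $Z_0$ is the
projection of $Z$ to the eigenspaces of $\Theta$ whose eigenvalues are $n$th roots of unity.
Therefore $\|Z_0\|\le C|\e|n$, with $C$ independent of $n$ and $p$. We compute
$$
(\Id+X)\,D_pf^n_\e\,(\Id+X)^{-1}=S^n(e^{n\NN}+Z_0)=S^ne^{n\NN'},
$$
where $\NN'=\NN+Z_0/n$. The matrix $\NN'$ commutes with $S^n$, and $(\NN')^i=\NN^i$ for
$i\ge2$. Also, $\ker\NN'\supset\ker\NN$ and $\|\NN'-\NN\|\le C|\e|$, so these kernels coincide
for small $\e$. Thus $\NN'$ and $\NN$ have the same Jordan form on each eigenspace of $S^n$, and
$D_pf^n_\e$ is conjugate to $L^n=S^ne^{n\NN}$.

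\subsection{Construction of Example \ref{ex3}}
For a large integer $N$ we take
$$
L=\begin{pmatrix}2N&0&1\\1&N&0\\0&1&0\end{pmatrix}\in SL(3,\Z).
$$
Its characteristic polynomial $z(z-N)(z-2N)-1$ is irreducible and has real roots close to $0$,
$N$ and $2N$. The eigenvector for a root $z$ is $(z-N,1,1/z)$. Hence $E^u$ has a basis
$e_1=(1,0,a)$, $e_2=(0,1,b)$, where $a,b\to0$ as $N\to\infty$. We declare this basis of $E^u$
orthonormal. In it
$$
L|_{E^u}=M=\begin{pmatrix}2N+a&b\\1&N\end{pmatrix}.
$$
In this subsection $C$ does not depend on $N$, $o(1)$ refers to $N\to\infty$, and $\T^3$ carries
the standard metric. For $0\le\tau\le20$ we set $f_\tau=L\circ S_2\circ S_1$, where
$$
S_1(x)=x+\frac{\tau}{2\pi}\sin(2\pi x_2)\,e_1,\qquad
S_2(x)=x+\frac{\tau}{2\pi}\sin(2\pi x_1)\,e_2 .
$$
Then $Df_\tau$ preserves $E^u$ and coincides with $L$ on $\R^3/E^u$. On $E^u$ it equals
$MG_\tau(x)$, where
$$
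G_\tau(x)=\begin{pmatrix}1&0\\ \tau\cos2\pi x_1'&1\end{pmatrix}
\begin{pmatrix}1&\tau\cos2\pi x_2\\0&1\end{pmatrix},
\qquad x_1'=x_1+\frac{\tau}{2\pi}\sin2\pi x_2 .
$$
So $Df_\tau$ expands $E^u$ by at least $N/C$ and contracts the quotient. Thus $f_\tau$ is a
volume preserving Anosov diffeomorphism. Its stable exponent and the sum of its unstable
exponents are those of $L$. By the Pesin formula the volume has maximal entropy. At the fixed
point $0$,
$$
\operatorname{tr}D_0f_\tau-\operatorname{tr}L=(1+b)\tau+N\tau^2 ,
$$
so $f_\tau$ is not $C^1$ conjugate to $L$ for any $\tau>0$.

Let $\lambda(\tau)$ be the top exponent of the volume. It remains to find $\tau>0$ with
$\lambda(\tau)=\chi_2$. We show that $\lambda(\tau)\le\chi_2$ for small $\tau$, that
$\lambda(20)>\chi_2$, and that $\lambda$ is continuous.

For small $\tau$ we apply Lemma \ref{jacobian} with $k=1$, $\V'=0$ and $\V=\E^1$. By Jensen's
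inequality the middle exponent is at least $\chi_1$, and hence $\lambda(\tau)\le\chi_2$.

Now let $\tau=20$. We push forward almost constant line fields, as in \cite{BC}. Anosov
diffeomorphisms whose top exponent exceeds that of the linear part appeared earlier in
\cite{CS}. Let $\xi_0$ be a constant line field in $E^u$ and let $\xi_{n+1}=(f_\tau)_*\xi_n$.
The Lipschitz constants $\Lambda_n$ of $\xi_n$ along $E^u$ satisfy
$\Lambda_{n+1}\le C(1+\Lambda_n)/N$. So $\Lambda_n=o(1)$ uniformly in $n$. Representing lines by
unit vectors and using invariance of the volume, we get
$$
\lambda(20)\ge\inf_n\int_{\T^3}\log|MG_\tau\xi_n|
\ge\log N+\inf_n\int_{\T^3}\log|G_\tau\xi_n|-o(1).
$$
We average the last integrand over the squares $x+[0,1]e_1+[0,1]e_2$. On each square $\xi_n$ is
within $o(1)$ of a constant unit vector $v=(v_1,v_2)$, and $(x_1',x_2)$ is uniformly distributed
modulo $1$. The second coordinate of $G_\tau v$ is
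$$
v_2+\tau\cos2\pi x_1'\cdot(v_1+\tau v_2\cos2\pi x_2).
$$
For real $p$ and $q$, Jensen's formula gives
$$
\int_0^1\log|p+q\cos2\pi\theta|\,d\theta\ge\log\frac{\max\{|p|,|q|\}}2 .
$$
We apply this first in $x_1'$ and then in $x_2$. It follows that the average of $\log|G_\tau v|$
is at least $\log(\tau/(4\sqrt2))>\log3.5$. Therefore $\lambda(20)>\log3N>\chi_2$ for large $N$.

Finally we prove continuity. We write $(S_2\circ S_1)^{-1}=\Id+\phi_\tau$, where
$\phi_\tau:\T^3\to E^u$ has $C^1$ norm at most $C$. For $h_\tau=\Id+\psi$ with
$\psi:\T^3\to E^u$, the equation $h_\tau\circ L=f_\tau\circ h_\tau$ reads
$$
\psi=u+\phi_\tau\circ(\Id+u),\quad\text{where } u=L^{-1}\circ\psi\circ L .
$$
For large $N$ the right side is a contraction in $C^0$ which depends continuously on $\tau$. It
preserves a fixed ball in $C^{1/2}$, because
$\|u\|_{C^{1/2}}\le CN^{-1/2}\|\psi\|_{C^{1/2}}$. So the fixed point is bounded in $C^{1/2}$
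and, by interpolation, continuous in $\tau$ in $C^{1/3}$. A continuous map that is homotopic to
the identity and commutes with $L$ is a translation. Hence $h_\tau$ differs from a
Franks--Manning conjugacy by a translation. Thus it is a conjugacy, and it preserves the volume,
which is the measure of maximal entropy of both maps.

Therefore $\lambda(\tau)$ is the top exponent of the cocycle $MG_\tau\circ h_\tau$ over $L$ with
respect to the volume. These cocycles depend continuously on $\tau$ in $C^{1/3}$. Their values
have condition number at most $C$, so they are fiber bunched for large $N$. By the theorem of
Backes, Brown and Butler \cite{BBB}, the exponents with respect to an ergodic fully supported
measure with local product structure vary continuously among fiber bunched H\"older
$GL(2,\R)$-valued cocycles over a subshift of finite type. Coding $L$ by a Markov partition, we
conclude that $\lambda$ is continuous. Hence $\lambda(\tau)=\chi_2$ for some $\tau\in(0,20)$, and
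we take $f=f_\tau$.

\end{document}
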